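\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\m}{{\mathbf m}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\dd}{\partial}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ms}{\par\medskip}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\begin{document}
\title[Links of isolated hypersurface singularities]{Highly connected manifolds as links\\ of isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
By a theorem of Milnor, the link of an isolated hypersurface singularity of dimension $n$ is $(n-2)$-connected and bounds a parallelizable manifold. We prove the converse, up to orientation-preserving diffeomorphism, for every even $n\ge 4$ and for $n=3,7$. In these dimensions this extends Brieskorn's theorem on homotopy spheres to manifolds with arbitrary homology. In particular, every closed simply connected spin $5$-manifold is the link of a hypersurface singularity. We also show that the nullity and the discriminant form of the Milnor lattice of a surface singularity in $\C^3$ are subject to no restriction. The singularities are constructed by iterating deformations of L\^e-Yomdin type. The invariants of the link are additive in this process, and the contributions of the single steps are calculated with the Thom-Sebastiani theorem.
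\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bigskip\noindent
Let $f:(\C^{n+1},0)\to(\C,0)$ be a holomorphic germ with an isolated critical point. Its link $K_f$ is a closed oriented manifold of dimension $2n-1$. Milnor \cite{Mi} showed that
$$\text{$K_f$ is $(n-2)$-connected and bounds a parallelizable manifold.}\leqno(1)$$
For $n\ge3$, Brieskorn \cite{Br1} proved that every homotopy sphere satisfying (1) is a link. The manifolds satisfying (1) are classified by the work of Wall \cite{Wa1}, \cite{Wa3} and Durfee \cite{Du}, and one may ask which of them are links. See \cite{Ko2} for the general problem of recognizing links.

Many examples are obtained from weighted homogeneous polynomials, see \cite{BG}. These cannot suffice, since their links carry circle actions without fixed points. For instance, by Koll\'ar \cite{Ko1} there is no such action on a simply connected $5$-manifold with $H_2=(\Z/2\oplus\Z/4)^2$. As far as we know, the set of links has not been determined for any $n\ge 3$. Our main result is as follows.
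\msn
{\bf Theorem 1.} {\it Assume that $n$ is even and at least $4$, or that $n\in\{3,7\}$. Let $M$ be a closed oriented $(n-2)$-connected smooth manifold of dimension $2n-1$ which bounds a compact parallelizable manifold. Then there is a polynomial $f$ in $n+1$ variables with an isolated critical point at $0$ such that $K_f$ is orientation-preservingly diffeomorphic to $M$.}
\msn
{\bf Corollary 1.} {\it A closed smooth $5$-manifold is the link of an isolated hypersurface singularity in $\C^4$ if and only if it is simply connected and spin.}
\ms
We denote by $\La_f$ the Milnor lattice of $f$, that is, the middle homology of the Milnor fiber with its intersection form. For an even symmetric lattice $\La$, possibly degenerate, set
$$\iota(\La):=(r,q),$$
where $r$ is the rank of the radical and $q$ is the discriminant quadratic form, see (1.1) below. Adding squares of new variables reduces Theorem~1 to the next two assertions, which concern surfaces and threefolds.
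\msn
{\bf Theorem 2.} {\it For any even lattice $\La$ and any integer $N\ge1$, there is a germ $f$ on $(\C^3,0)$ with an isolated critical point such that}
$$\iota(\La_f)=\iota(\La),\qquad\sgn\La_f\equiv\sgn\La\pmod{8N}.\leqno(2)$$
\msn
{\bf Theorem 3.} {\it For any finite abelian group $A$ and any $r\ge0$, there is a germ $f$ on $(\C^4,0)$ with an isolated critical point such that}
$$H_2(K_f,\Z)\cong\Z^r\oplus A\oplus A.\leqno(3)$$
\ms
Every nondegenerate symmetric $\Q/\Z$-valued form on a finite abelian group comes from an even lattice \cite{Wa2}. The linking form of $K_f$ is, up to sign, the discriminant bilinear form of $\La_f$, see \cite{Du}, \cite{LW}. So Theorem~2 has the following consequence.
\msn
{\bf Corollary 2.} {\it Every finitely generated abelian group, with any nondegenerate symmetric linking form on its torsion subgroup, is the first homology of the link of an isolated surface singularity in $\C^3$.}
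\ms
For odd $n\ge5$ with $n\ne7$, Theorem~3 still shows that every group allowed by (1) is the homology of a link. In these dimensions the manifolds have further invariants with values in $\Z/2$. We do not control them, and the analogue of Theorem~1 is left open there.

The construction goes back to Yomdin \cite{Yo} and L\^e \cite{Le}: a germ $F$ with a singular curve is deformed by terms of high order. The effect on the Milnor monodromy and on the spectrum is known from \cite{Si}, \cite{Sai}. We consider instead the monodromy $h$ of the hyperplane sections of $\{F=0\}$. If the link of the transversal singularity is a homology sphere, the cokernel of $h-1$ is additive, together with its quadratic form (Lemma~3.2). For surfaces this is a form of splicing as in \cite{EN}. Moreover, any one-parameter deformation of the transversal singularity of sufficiently high order can be inserted (Lemma~3.3). It may again have a singular curve, and so the process can be iterated, adding one indecomposable summand at a time. For surfaces we keep a curve of cusps until the last step, and use it to adjust the signature, as in Brieskorn's series $x^3+y^2+z^{6k-1}$.

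In Section~1 we collect facts on Milnor lattices, and deduce Theorem~1 from Theorems~2 and 3. In Section~2 we express the invariants of the link in terms of $h$. In Section~3 we establish the two lemmas just mentioned. In Sections~4 and 5 we prove Theorems~2 and 3.

\sect{1. Milnor lattices and links}
In this section we recall discriminant forms, calculate them for certain cyclic covers, and reduce Theorem~1 to Theorems~2 and 3. Homology has integer coefficients throughout.
\msn
{\bf 1.1. Discriminant forms.} Let $\La$ be an even lattice whose radical has rank $r$. The cokernel of $\La\to\La^*$ has rank $r$. Its torsion elements are represented by the $b\in\La_\Q$ with $b\cdot\La\subset\Z$, and the discriminant form is $q(b):=b\cdot b\in\Q/2\Z$. We take the pairs $\iota(\La)=(r,q)$ up to isomorphism, and add them by orthogonal sum. The following facts can be found in \cite[Section 1]{Ni}, see also \cite{Wa2}.
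\ms
(a) The form $q$ is an orthogonal sum of discriminant forms of $\Z_p$-lattices of the shapes
$$\langle\theta p^k\rangle\quad(\theta\in\Z_p^*),\qquad 2^k{\bf U},\qquad 2^k{\bf V}\qquad(k\ge1).\leqno(1.1.1)$$
Here ${\bf U}$ and ${\bf V}$ are the two even unimodular $\Z_2$-lattices of rank $2$. They are distinguished by their determinants, which are $7$ and $3$ modulo $8$.

(b) The signature of $\La$ modulo $8$ is determined by $q$.

(c) Two even lattices with the same $\iota$ and the same signature become isomorphic after adding suitable numbers of hyperbolic planes to them.
\msn
{\bf 1.2. Thom-Sebastiani theorem.} The group $\La_f$ carries the unimodular Seifert form $L$, for which the Milnor monodromy $T$ is an isometry. Up to a sign depending only on $n$, the intersection form is
$$L(a,b)+(-1)^nL(b,a)=L(a-Ta,b).\leqno(1.2.1)$$
For a sum of two functions in separate variables, the monodromy is the tensor product of the monodromies. The same holds for the Seifert form, up to a sign depending only on the numbers of variables, see \cite{Sak}, \cite[Chapter 2]{AGV}. In particular, adding two squares multiplies the intersection form by $-1$.

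Let $\psi$ be a reduced plane curve germ with branches $C_0,\dots,C_s$. Define a symmetric $s\times s$ matrix $\Xi$ by
$$\Xi_{ij}:=-C_i\cdot C_j\quad(i\ne j),\qquad\Xi_{ii}:=\textstyle\sum_{0\le j\le s,\ j\ne i}C_i\cdot C_j.\leqno(1.2.2)$$
It is positive definite, being strictly diagonally dominant.
\msn
{\bf Lemma 1.3.} {\it Let $e=p^k$ be a prime power. Assume that all eigenvalues of the monodromy of $\psi$ have order prime to $p$. Then $\La_{\psi+y^e}$ is nondegenerate, and its discriminant form is that of the $\Z_p$-lattice $-e(e-1)\Xi$.}
\msn
{\it Proof.} The kernel $H_1$ of $T-1$ on $\La_\psi$ is generated by the boundary circles of the Milnor fiber, subject to the relation that their sum is zero. Their linking numbers are the $C_i\cdot C_j$. Hence $L|_{H_1}=\pm\Xi$. Since $L(H_1,(T-1)\La_\psi)=0$ and $\Xi$ is definite, $H_1$ meets the image of $T-1$ trivially. So the characteristic polynomial of $T$ is $(t-1)^s\Delta(t)$ with $\Delta(1)\ne0$, and $\Delta(1)$ is prime to $p$ by the assumption. We get a $T$-stable decomposition
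$$\La_\psi\otimes\Z_p=(H_1\otimes\Z_p)\oplus H',$$
which is orthogonal for $L$ on both sides.

Let $\lambda$ be a root of $\Delta$, and let $\zeta\ne1$ satisfy $\zeta^e=1$. The order of $\lambda\zeta$ has two distinct prime factors, and so $1-\lambda\zeta$ is an algebraic unit. By (1.2), the lattice $\La_{\psi+y^e}$ therefore has determinant $\pm e^s$. Over $\Z_p$ it is the sum of an even unimodular lattice coming from $H'$ and of $-\Xi\otimes A_{e-1}$, where $A_{e-1}$ is the positive definite root lattice. (The sign is fixed by the case of a node.) Finally, $A_{e-2}\subset A_{e-1}$ is unimodular over $\Z_p$, and its orthogonal complement is $\langle e(e-1)\rangle$. Lemma~1.3 follows.
\msn
{\bf 1.4. Proofs of Theorem 1 and Corollary 1.} We assume Theorems~2 and 3. By finite determinacy it is enough to find a holomorphic germ $f$.

Write $M=\dd W$ with $W$ parallelizable. After framed surgery we may assume that $W$ is $(n-1)$-connected \cite{KM}. Then $W$ is obtained from a disk by attaching $n$-handles \cite{Sm2}, and the same holds for Milnor fibers. By \cite{Wa1}, such a handlebody is determined by its intersection form together with the normal bundles of the embedded $n$-spheres. These bundles lie in the kernel of $\pi_{n-1}(SO_n)\to\pi_{n-1}(SO)$. This kernel is detected by the Euler number for even $n$, and vanishes for $n=3,7$. So in our cases the intersection form alone determines the oriented handlebody. Orthogonal sums correspond to boundary connected sums, and a hyperbolic plane corresponds to $S^n\times S^n$ minus a disk.

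Let $n$ be even, and let $N$ be the order of the finite group $bP_{2n}$ of homotopy spheres bounding parallelizable manifolds \cite{KM}. Apply Theorem~2 to $H_n(W)$ with its form multiplied by $(-1)^{(n-2)/2}$, and add $n-2$ squares. We obtain $f$ satisfying (2) with $\La=H_n(W)$. Adding $N$ copies of $E_8$, or of $-E_8$, to the form of $W$ does not change the boundary. So we may assume that the signatures are equal. Then $K_f\cong M$ by (1.1)(c).

Let $n=3$ or $7$. A skew-symmetric integral form is the sum of a zero form and of positive multiples of the hyperbolic plane. Its cokernel thus has the shape $\Z^r\oplus A\oplus A$, and determines the form up to hyperbolic planes. This cokernel is $H_{n-1}$ of the boundary. So the assertion follows from Theorem~3, adding four squares if $n=7$. This proves Theorem~1.

By Smale \cite{Sm1}, a closed simply connected spin $5$-manifold is determined by $H_2$, which has the shape (3). Corollary~1 thus follows from (1) and Theorem~3.

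\sect{2. Monodromy of hyperplane sections}
In this section we attach invariants to certain one-parameter families of curves and surfaces, and compare them with those of the link when the fibers are smooth. From now on $n\in\{2,3\}$.
\msn
{\bf 2.1. Families.} Let $\m=(m_1,\dots,m_n)$ consist of pairwise coprime integers $m_i\ge2$, and set $g_\m:=\sum_ix_i^{m_i}$. The link of $g_\m$ is an integral homology sphere, and its Milnor lattice is unimodular \cite{Br1}. A {\it family of type} $\m$ is a germ
$$F\in\C\{x,z\}\quad\text{with}\quad F(x,0)=g_\m(x).$$
It has {\it depth at least} $R$ if $z^R$ divides $F-g_\m$. For a small closed ball $B\subset\C^n$ and $|z|$ much smaller than its radius, the {\it fiber} over $z$ is $\{x\in B\mid F(x,z)=0\}$. The singular points of the fibers form a germ $\Ga_F$. This is either a curve, finite over the $z$-disk, or just the origin. In the latter case we call the family {\it smooth}. The germ $F$ then has at most an isolated critical point.

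The fibers form a topological fiber bundle over a small punctured disk. Let $H(F)$ be the homology in degree $n-1$ of a fiber of this bundle, and let $h$ be its monodromy. Set
$$C(F):=\Coker\bigl(h-1:H(F)\to H(F)\bigr).$$
Suppose that $F-g_\m$ involves only monomials in $x$ of weighted degree less than that of $g_\m$. Then the family is equisingular at infinity, and the fibers may be replaced with the whole affine hypersurfaces.
\msn
{\bf 2.2. Families of curves.} Assume $n=2$, and that all singular points of the fibers are unibranch. A fiber is then a topological surface with one boundary circle. So $H(F)$ has a unimodular skew-symmetric form $\langle\,,\rangle$. We choose its sign so that the Picard-Lefschetz formula reads $\xi\mapsto\xi+\langle\xi,v\rangle v$.

The Hamiltonian vector field of $F(\cdot,z)$ has no zero on the smooth part of the fiber. On the normalization it vanishes to the even order $2\delta$ over a singular point with delta invariant $\delta$. By \cite{Jo}, it therefore defines a function
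$$\kappa:H(F)\to\Z/2\quad\text{with}\quad\kappa(a+b)=\kappa(a)+\kappa(b)+\langle a,b\rangle.$$
The value of $\kappa$ on an embedded circle in the smooth part is one plus the winding number of the circle relative to the vector field. This function is invariant under $h$, and equals $1$ on the vanishing cycle of a node. It is not affected by a change of coordinates, or by multiplying $F$ by a unit, since these multiply the vector field by a function without zeros on the ball.

A torsion element of $C(F)$ is represented by some $a\in H(F)$ of the form $a=(h-1)\xi$ with $\xi\in H(F)_\Q$. Set
$$q_F(a):=\langle\xi,a\rangle+\kappa(a)\in\Q/2\Z,\qquad\iota(F):=({\rm rank}\,C(F),\,q_F).\leqno(2.2.1)$$
This is independent of $\xi$, since the kernel and the image of $h-1$ are orthogonal. If $a$ is replaced with $a+(h-1)b$ for $b\in H(F)$, both terms of $q_F(a)$ change by $\langle a,b\rangle+\langle a,hb\rangle+\langle b,hb\rangle$ modulo $2$. So $q_F$ is a well-defined quadratic form. If $C(F)$ has finite odd order, the values of $q_F$ have odd order. They are then determined by their classes modulo $\Z$, and hence do not depend on $\kappa$.
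\msn
{\bf Proposition 2.3.} {\it Let $F$ be a smooth family. If $n=2$, then $\iota(\La_F)=\iota(F)$. If $n=3$, then $H_2(K_F)\cong C(F)$.}
\msn
{\it Proof.} We use $B\times D$ as a Milnor neighborhood, with $D$ a small disk. Assume first $n=3$. The link is the union of the mapping torus $E$ of the monodromy and of $\Sigma\times D$, where $\Sigma$ is the link of $g_\m$. Since the fiber is simply connected, the Wang sequence gives $H_2(E)=C(F)$ and $H_1(E)=\Z$. Since $\Sigma$ is a homology $3$-sphere, the Mayer-Vietoris sequence gives $H_2(K_F)=H_2(E)$.

Assume now $n=2$, and put $H:=H(F)$. For a small general affine function $l(x)$, the surface $\{F+l=0\}\subset B\times D$ is a Milnor fiber of $F$, and $z$ is a Lefschetz fibration on it. Let $v_1,\dots,v_k\in H$ be its vanishing cycles, ordered so that $h=\tau_k\cdots\tau_1$ for the associated transvections $\tau_i$. The Milnor fiber is obtained by attaching $2$-handles along the $v_i$ in successive fibers, with framing $-1$ relative to the fiber \cite{Ka}. It is simply connected. So we have an exact sequence
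$$0\to\La_F\to\Z^k\buildrel v\over\to H\to0,\qquad v(e_i)=v_i.$$
The intersection form is the restriction of $-S$, where
$$S(e_i,e_i)=1,\qquad S(e_j,e_i)=-\langle v_j,v_i\rangle,\quad S(e_i,e_j)=0\quad(j<i).\leqno(2.3.1)$$
Note that $S$ is unimodular, and that
$$S(b,b')-S(b',b)=-\langle vb,vb'\rangle,\qquad S(b,b)\equiv\kappa(vb)\pmod2.\leqno(2.3.2)$$
For $\xi\in H$, let $w(\xi)\in\Z^k$ have the components $w_i=\langle\tau_{i-1}\cdots\tau_1\xi,v_i\rangle$. Then $\tau_i\cdots\tau_1\xi=\xi+\sum_{j\le i}w_jv_j$, which gives
$$v\,w(\xi)=(h-1)\xi,\qquad S(w(\xi),b)=\langle\xi,vb\rangle.\leqno(2.3.3)$$
The map $\Z^k\to\La_F^*$, $b\mapsto-S(b,\cdot)$, is surjective. Its kernel is $w(H)$, by (2.3.3) and the unimodularity of $H$. Hence
$$\Coker(\La_F\to\La_F^*)=\Z^k/(\La_F+w(H))=C(F).$$
Suppose that $a=vb=(h-1)\xi$ with $b\in\Z^k$ and $\xi\in H_\Q$. Its class is represented by $b':=b-w(\xi)\in(\La_F)_\Q$. By (2.3.2--3) we have $S(w(\xi),b')=0$ and $S(b,w(\xi))=\langle\xi,a\rangle$. Thus
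$$-S(b',b')=\langle\xi,a\rangle-S(b,b)\equiv q_F(a)\pmod{2\Z}.$$
This proves Proposition~2.3.
\msn
{\bf Remark 2.4.} Let $n=2$ and $F=g_\m+z^KU$, with $U$ a unit and $K\ge1$ prime to $m_1m_2$. This family is smooth, since $g_\m/U$ is transformed into $g_\m$ by a change of the coordinates $x$ depending on $z$. Absorbing $U$ into $z$ shows that $F$ is a Brieskorn singularity with pairwise coprime exponents. So $\iota(F)=0$ by Proposition~2.3.

\sect{3. Deformations of L\^e-Yomdin type}
In this section we insert one family into the singular curve of another, and show that their invariants are added.
\msn
{\bf 3.1. Charts.} Let $F$ be a family such that $\Ga_F$ is an irreducible curve, with normalization $t\mapsto(p(t),t^d)$. A {\it chart of type} $\m'$ is a holomorphic map
$$\pi(X,t)=(\pi_t(X),t^d),$$
defined near $B'\times\{0\}$ for a closed ball $B'\subset\C^n$, which is injective on $\{t\ne0\}$ and satisfies
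$$\pi_0=0,\qquad\pi_t(0)=p(t),\qquad F\circ\pi=t^\gamma g_{\m'}(X)\quad\text{for some }\gamma\in\Z.\leqno(3.1.1)$$

Suppose that, after translation by $p(t)$ and a polynomial change of coordinates over $\C\{t\}[t^{-1}]$, we can write
$$F=\textstyle\sum_iX_i^{m'_i}\,U_i(X,t)\quad\text{with}\quad U_i(0,t)\not\equiv0.\leqno(3.1.2)$$
Then a chart of type $\m'$ exists. Indeed, the Chinese remainder theorem gives arbitrarily large $\nu_i$ such that
$$\gamma:=m'_i\nu_i+\ord_tU_i(0,t)\leqno(3.1.3)$$
is independent of $i$. Substituting $t^{\nu_i}X_i$ for $X_i$ turns $t^{-\gamma}F$ into a sum of the $X_i^{m'_i}$ multiplied by units, and we absorb roots of these units into the $X_i$. For large $\nu_i$ the images of $B'$ for the $d$ values of $t$ over a given $z$ are disjoint. We can also arrange that $\pi_t(X)\equiv p(t)$ modulo any given power of $t$.

Condition (3.1.2) holds with $\m'=(3,2)$ if $n=2$ and the singular points of the fibers over $z\ne0$ are ordinary cusps. For this, make the quadratic part a multiple of $X_2^2$, and remove the term $X_1^2X_2$ by adding a multiple of $X_1^2$ to $X_2$. All remaining monomials are divisible by $X_1^3$ or $X_2^2$.
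\msn
{\bf Lemma 3.2.} {\it Let $\pi$ be a chart of type $\m'$ for $F$. There is $R_0\ge 1$ such that the following holds for every $\rho\in z^{R_0}\C\{x,z\}$. The germ
$$F':=g_{\m'}+t^{-\gamma}\rho\circ\pi$$
is a family of type $\m'$ with parameter $t$, and $\pi$ identifies $\Ga_{F'}\setminus\{0\}$ with $\Ga_{F+\rho}\setminus\{0\}$, preserving the singularities of the fibers. We have
$$C(F+\rho)\cong C(F)\oplus C(F').$$
If $n=2$ and the fibers of $F'$ have only unibranch singularities, then}
$$\iota(F+\rho)=\iota(F)+\iota(F').$$
\msn
{\it Proof.} Let $Z$ be the complement in $B\times D$ of the image under $\pi$ of $({\rm Int}\,B')\times\{t\ne0\}$, where $D$ is a small closed disk. This set is compact and subanalytic, and it meets $\Ga_F$ only at the origin. The \L ojasiewicz inequality gives $c>0$ and $R_0$ such that
$$|F|+|\dd_xF|\ge c\,|z|^{R_0-1}\quad\text{on }Z.$$
We may assume $dR_0>\gamma$, so that $F'$ is a family. Shrink $B$, if necessary, so that $\rho$ converges on it.

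Consider the fibers of $F+s\rho$ for $0\le s\le1$ and small $z\ne0$. They are smooth inside $Z$ by the above inequality. They are transversal to $\dd B$ and to the spheres $\pi_t(\dd B')$, since their equations there are small perturbations of $g_\m$ and of $g_{\m'}$. This proves the assertion on singular points. By Ehresmann's theorem, the parts $O$ of the fibers lying in $Z$ form isomorphic bundles over a small circle for all $s$. The bound needed on $|z|$ depends only on bounds for $\rho/z^{R_0}$ and its first derivatives.

A fiber of $F$ is the union of $O$ and of $d$ cones. A fiber of $F+\rho$ is the union of $O$ and of $d$ fibers of $F'$. In both cases the pieces are glued along copies of the link of $g_{\m'}$. This is a homology sphere, and for $n=2$ it is a circle which bounds in the fiber of $F'$. The Mayer-Vietoris sequence thus gives a monodromy-invariant decomposition
$$H(F+\rho)=H(F)\oplus H(F')^{\oplus d}.\leqno(3.2.1)$$
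For $n=2$ it is orthogonal. It is also compatible with $\kappa$, since winding numbers of circles in $O$ are independent of $s$, and those in the other pieces may be calculated in the chart.

The $d$ copies can be identified so that the monodromy acts on them by
$$(a_1,\dots,a_d)\mapsto(h'a_d,a_1,\dots,a_{d-1}),$$
where $h'$ is the monodromy of $F'$. The inclusion of the first copy then induces an isomorphism of cokernels. It preserves the forms (2.2.1), because $h-1$ sends $(\xi,\dots,\xi)$ to $((h'-1)\xi,0,\dots,0)$. This proves Lemma~3.2.
\msn
{\bf Lemma 3.3.} {\it With the notation of Lemma~$3.2$, let $R\ge R_0$. There is $R_1$ such that every family of type $\m'$ and depth at least $R_1$ is isomorphic, as a deformation of the germ $\{g_{\m'}=0\}$ over the $t$-disk, to $g_{\m'}+t^{-\gamma}\rho\circ\pi$ for some $\rho\in z^R\C\{x,z\}$.}
\msn
{\it Proof.} Put $g:=g_{\m'}$, and let $g+\sum_{j=1}^\mu s_jb_j(X)$ be the miniversal deformation. Recall that a classifying map given on a closed subspace of the base of a deformation extends to a classifying map on the whole base, see \cite[Section II.1]{GLS}. In particular, a family of depth at least $R_1$ is induced by an arc $s(t)$ divisible by $t^{R_1}$.

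Set $k:=\mu+2$. By finite determinacy, an unfolding of $g$ by terms in $(X)^k$ is trivial. The $\C\{z\}$-linear map
$$\pi^*:\C\{x,z\}\to\C\{X,t\}/(X)^k$$
has a cokernel of finite length. Indeed, the target is a finite $\C\{z\}$-module, and for $z\ne0$ polynomials in $x$ of bounded degree realize arbitrary jets of order less than $k$ at the $d$ points of $\Ga_F$. So there are $a\ge 0$ and $\rho_{jl}\in z^R\C\{x,z\}$, for $1\le j\le\mu$ and $0\le l<d$, such that
$$t^{-\gamma}\rho_{jl}\circ\pi=t^{a+l}b_j+E_{jl}\quad\text{with}\quad E_{jl}\in(X)^k\,\C\{X,t\}.$$
Consider the deformation
$$g+\textstyle\sum_js_jb_j+\sum_{j,l}u_{jl}E_{jl}(X,t)$$
with parameters $(s,u,t)$. It is trivial over $\{s=0\}$. Hence it has a classifying map of the form $P(s,u,t)\,s$, with $P$ a holomorphic matrix. Here $P(0)$ is the identity, since it is the Kodaira-Spencer map in the $s$-directions.

Take $\rho=\sum_{j,l}u_{jl}(z)\rho_{jl}$ with $u(0)=0$, and put $\sigma_j:=\sum_lu_{jl}t^l$. Then $g+t^{-\gamma}\rho\circ\pi$ is induced by the arc $t^aP(t^a\sigma,u,t)\,\sigma$. Set $R_1:=a+d$. We have to solve
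$$P(t^a\sigma,u,t)\,\sigma=t^{-a}s(t).\leqno(3.3.1)$$
Expand both sides in the basis $1,t,\dots,t^{d-1}$, using $t^d=z$. This gives $d\mu$ holomorphic equations in $z$ and the $d\mu$ unknowns $u_{jl}$. They are satisfied at $(u,z)=0$. Their derivative in $u$ at this point is multiplication by $P(0,0,t)$ on $(\C[t]/t^d)^\mu$, which is invertible. The implicit function theorem gives the solution $u(z)$, and Lemma~3.3 is proved.

\sect{4. Proof of Theorem 2}
In this section we realize any pair $(r,q)$ by a family of cuspidal curves, and then smooth the cusps so as to obtain the required signature. Here $n=2$.
\msn
{\bf 4.1. Building blocks.} Let $m\ge3$ be odd, and let $\ell=2^k\ge2$. We describe four kinds of families $F(x,y,z)$. In each case $\Ga_F$ is irreducible and (3.1.2) holds, so that $F$ has a chart of type $(m,\ell)$. The exponents $a,c$ below may be taken arbitrarily large in their congruence classes. So each value of $\iota(F)$ obtained is realized with arbitrarily large depth.
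\ms
(i) {\it The free part.} For $\ell=2$ and $c$ even, set
$$F=y^2+x^m\bigl((x-z^c)^2-z^{2c+1}\bigr).$$
This has type $(m+2,2)$. Substituting $y=x^{(m-1)/2}z^{3c/2}w$ and $x=z^c\xi$, we see that the normalizations of the fibers are the curves
$$w^2+\xi\bigl((\xi-1)^2-z\bigr)=0.$$
These are punctured tori, and the monodromy is a Dehn twist along a nonseparating circle. Hence $\iota(F)=(1,0)$.
\ms
(ii) {\it Doubling $\ell$.} For $c$ prime to $2m$, set
$$F=x^m+(y^2-z^c)^\ell.$$
This has type $(m,2\ell)$. The substitution $x=-w^\ell$ identifies the normalizations of the fibers with the curves $w^m=y^2-z^c$. Hence $\iota(F)=0$ by Remark~2.4.
\ms
(iii) {\it Odd torsion.} For a power $e>1$ of an odd prime $p$, and $c$ prime to $p$, set
$$F=y^\ell+(x^e-z^c)^m.$$
This has type $(em,\ell)$. The substitution $y=w^m$ identifies the normalizations of the fibers with the fibers of the smooth family $x^e+w^\ell-z^c$. If $c$ is odd, then $\iota(F)=0$.

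Let $c\equiv2\pmod4$. The curve $\psi=w^\ell-z^c$ has two branches with intersection number $\ell c/4$, and its monodromy has order prime to $p$. Apply Lemma~1.3 and Proposition~2.3. Since the discriminant group has odd order, $\kappa$ plays no role, and we get $\iota(F)=(0,q)$, where $q$ is the discriminant form of the $\Z_p$-lattice $\langle-e(e-1)\ell c/4\rangle$. As $c$ varies, all lattices $\langle\theta e\rangle$ occur up to isomorphism.
\ms
(iv) {\it Torsion of exponent $\ell$.} For odd $a<c$, set
$$F=y^\ell+x^mu,\qquad\text{where}\quad u=x^2-z^c\quad\text{or}\quad u=(x-z^a)(x-z^c).$$
This has type $(m+2,\ell)$. Put $\nu:=\ord u(0,z)$. To calculate $\iota(F)$, choose $b\gg0$ prime to $m$ with $b+\nu$ odd, and apply Lemma~3.2 with $\rho=-z^bu$. Then
$$F+\rho=y^\ell+\psi\quad\text{with}\quad\psi:=(x^m-z^b)\,u,\qquad F'=X^m+Y^\ell+t^{b+\nu-\gamma}U,$$
where $U$ is a unit. By (3.1.3), the integer $\gamma$ is even and congruent to $\nu$ modulo $m$. So $b+\nu-\gamma$ is prime to $m\ell$. Remark~2.4 and Proposition~2.3 now give
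$$\iota(F)=\iota(\La_{\psi+y^\ell}).$$

The function $\psi$ is Newton nondegenerate. By \cite{Va}, the order of each eigenvalue of its monodromy divides the weighted degree of an edge of the Newton polygon, taken with respect to primitive weights. For the two choices of $u$, these degrees are
$$(m+2)c,\ \ m(b+\nu)\qquad\text{and}\qquad(m+2)a,\ \ (m+1)c+a,\ \ m(b+\nu).$$
All are odd. By Lemma~1.3 we thus have $\iota(F)=(0,q)$, where $q$ is the discriminant form of the $\Z_2$-lattice $-\ell(\ell-1)\Xi$, with
$$\Xi=(mc)\qquad\text{or}\qquad\Xi=\begin{pmatrix}(m+1)a&-a\\-a&mc+a\end{pmatrix}.$$
The first choice gives all $\langle\theta\ell\rangle$ as $c$ varies modulo $8$. The second matrix is even, and has the odd determinant $m(m+1)ac+ma^2$. If $m\equiv1\pmod4$, replacing $c$ with $c+2$ changes this by $4$ modulo $8$. In that case we obtain both $\ell\,{\bf U}$ and $\ell\,{\bf V}$.
\msn
{\bf 4.2. Iteration.} Call a family {\it cuspidal} if $\Ga_F$ is an irreducible curve and the singular points of the fibers over $z\ne0$ are ordinary cusps. Say that a pair $\iota$ is {\it available in type} $\m$ if there are cuspidal families $F$ of type $\m$ and arbitrarily large depth with $\iota(F)=\iota$. The constant family $x^3+y^2$ shows that $0$ is available in type $(3,2)$.

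Suppose that $\iota$ is available in type $(m,\ell)$. Consider a block of (4.1), of type $\m$ and with invariant $\iota_1$. Then
$$\text{$\iota+\iota_1$ is available in type $\m$.}\leqno(4.2.1)$$
Indeed, given $R$, we first choose the block $F$ with depth at least $R$. We then choose a cuspidal family of type $(m,\ell)$ with invariant $\iota$, so deep that Lemma~3.3 applies with $\max(R,R_0)$ in place of $R$. The resulting family $F+\rho$ has depth at least $R$. By Lemma~3.2 it is cuspidal, with invariant $\iota+\iota_1$.

Let $\iota(\La)=(r,q)$, and decompose $q$ as in (1.1.1). Start in type $(3,2)$, and apply (i) $r$ times. For $\ell=2,4,8,\dots$ in turn, add the summands of $q$ of exponent $\ell$ by (iv), and then double $\ell$ by (ii). Whenever a summand of rank two is to be added and $m\equiv3\pmod4$, first replace $m$ with $3m$ by using (iii) with $e=3$ and $c$ odd. When the $2$-primary part is exhausted, add the summands of odd order by (iii). After finitely many steps we have a cuspidal family $F$ with
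$$\iota(F)=\iota(\La).\leqno(4.2.2)$$
\msn
{\bf 4.3. Smoothing the cusps.} The local ring of $\Ga_F$ has finite colength in $\C\{t\}$. So there are functions $\psi_0,\psi_1\in\C\{x,y,z\}$ restricting to $t^a$ and $t^{a+1}$ for some $a\ge1$. By (3.1) we can choose a chart of type $(3,2)$ such that
$$\psi_i\circ\pi\equiv t^{a+i}\mod t^{a+2}(X,Y).$$
Call $\rho\in z^{R_0}\C\{x,y,z\}$ {\it good} if $t^{-\gamma}\rho\circ\pi=t^KU$, where $K\equiv1\pmod6$ and $U|_{t=0}$ is a nonzero constant. One of the functions $z^{R_0}\psi_0^i\psi_1^{6-i}$ $(0\le i\le5)$ is good. If $\rho$ is good, then $F+\rho$ has an isolated critical point, and
$$\iota(\La_{F+\rho})=\iota(\La),\leqno(4.3.1)$$
by (4.2.2), Lemma~3.2, Remark~2.4 and Proposition~2.3. Moreover, $\rho\,(\psi_1-\eta\psi_0)^6$ is again good for every $\eta\in\C$.
\msn
{\bf Lemma 4.4.} {\it Let $\rho$ be good, and let $f_\eta$ be the germ at $0$ of $F+\rho\,(\psi_1-\eta\psi_0)^6$. For sufficiently small $\eta\ne0$ we have}
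$$\sgn\La_{f_\eta}=\sgn\La_{f_0}+8.$$
\msn
{\it Proof.} The proof of Lemma~3.2 applies on a neighborhood $B\times D$ independent of small $\eta$. So the singular points of the fibers over $D\setminus\{0\}$ are those of
$$X^3+Y^2+t^{K'}U\omega^6,\qquad\omega\equiv t-\eta\mod t^2(X,Y),$$
where $K'\ge1$ and $U$ is a unit independent of $\eta$. At such a point, $|X|^2$ and $|Y|$ are bounded by a constant multiple of $|t^{K'}\omega^5|$. The equation of the fiber then gives
$$|t^{K'}\omega^6|\le{\rm const}\cdot|t^{K'}\omega^5|^{3/2}.$$
If $D$ is small, this forces $\omega=0$, and hence $X=Y=0$ and $t=\eta$. At this point the fiber has an ordinary cusp, and the surface has the singularity $X^3+Y^2+\omega^6$. The Milnor lattice $\La_2$ of the latter has signature $-8$ and a radical of rank $2$, see \cite{Br1}.

Now add a general affine function $l(x,y)$, much smaller than $\eta$. We obtain a Milnor fiber of $f_0$ with a Lefschetz fibration, whose critical values lie near $0$ or near $\eta^d$. Order the vanishing cycles so that those near $0$ come first, and write $v=(v',v'')$ accordingly, in the notation of the proof of Proposition~2.3. Then $v'$ is surjective, with kernel $\La_1:=\La_{f_\eta}$. The kernel of $v''$ is $\La_2$, and its image is the unimodular Milnor lattice $H''\cong\Z^2$ of the cusp. By (2.3.1), we get an orthogonal sum
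$$\La_1\oplus\La_2\subset\La_{f_0},$$
and $v''$ identifies the quotient with $H''$.

The local monodromy around $\eta^d$ is the identity on $H''$, by Proposition~2.3, since the radical of $\La_2$ has rank $2$. Let $w''$ be the map $w$ formed with the second group of vanishing cycles, and put $I:=w''(H'')$. By (2.3.3) we have $I\subset\La_2$, and
$$S(w''(\xi),(b',b''))=\langle\xi,v''b''\rangle\quad\text{for}\quad(b',b'')\in\La_{f_0}.$$
So $I$ is isotropic, and its orthogonal complement in $\La_{f_0}$ is $\La_1\oplus\La_2$. Passing to the orthogonal complement of an isotropic subspace preserves the signature. Thus $\sgn\La_{f_0}=\sgn\La_1-8$, which proves Lemma~4.4.
\msn
{\bf 4.5. End of the proof of Theorem 2.} Start with $F+\rho\,\psi_1^{6N}$ for a good $\rho$. Using Lemma~4.4, replace the $N$ factors $\psi_1^6$ one after another with factors $(\psi_1-\eta_j\psi_0)^6$. All the germs obtained satisfy (4.3.1), and the signature increases by $8$ at each step. By (1.1)(b), these signatures are congruent to $\sgn\La$ modulo $8$. So one of them is congruent to $\sgn\La$ modulo $8N$. This proves Theorem~2.

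\sect{5. Proof of Theorem 3}
In this section we realize the groups (3) with $r$ even by an explicit family having a curve of $E_8$-singularities, and then smooth this curve. Here $n=3$.
\msn
{\bf 5.1. Construction.} Write $r=2r'+\varepsilon$ with $\varepsilon\in\{0,1\}$. Let $e_1,\dots,e_s$ be a list consisting of the orders of the factors in a cyclic decomposition of $A$, then of $r'$ entries equal to $3$, and finally of enough entries equal to $1$ to make
$$m:=5+\textstyle\sum_je_j$$
prime to $6$. Choose integers $c_j>e_j$ prime to $e_j$ so that $k_j:=m+c_j-e_j$ satisfies
$$k_j\equiv0\pmod6\ \ \text{in the first group},\qquad k_j\equiv\pm2\pmod6\ \ \text{in the second}.$$
The first condition is compatible with $\gcd(c_j,e_j)=1$ because $m$ is prime to $6$. For the second, take $c_j$ even and congruent to $m$ modulo $3$. Set
$$F:=x_1^2+x_2^3+x_3^5\,\textstyle\prod_{j=1}^s\bigl((x_3-jz)^{e_j}-z^{c_j}\bigr).\leqno(5.1.1)$$
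This is a family of type $(2,3,m)$. The curve $\Ga_F$ is the $z$-axis, and there is a chart of type $(2,3,5)$ by (3.1.2).
\msn
{\bf Lemma 5.2.} {\it We have $C(F)\cong\Z^{2r'}\oplus A\oplus A$.}
\msn
{\it Proof.} The substitution $(x_1,x_2,x_3)=(z^{m/2}\xi_1,z^{m/3}\xi_2,z\xi_3)$ transforms the fibers into the affine surfaces
$$Y_z:\quad\xi_1^2+\xi_2^3+\xi_3^5\,\textstyle\prod_j\bigl((\xi_3-j)^{e_j}-z^{c_j-e_j}\bigr)=0.$$
So $h=\sigma^mh_0$, where $h_0$ is the monodromy of the $Y_z$ and
$$\sigma(\xi_1,\xi_2,\xi_3):=(-\xi_1,e^{2\pi i/3}\xi_2,\xi_3).$$
The family $Y_z$ extends over $z=0$, and it is equisingular at infinity and at $\xi=0$. Since $Y_0$ is an affine surface, we have $H_3(Y_0)=0$. This gives the exact sequence
$$0\to\textstyle\bigoplus_jV_j\to H(F)\to H_2(Y_0)\to0,\leqno(5.2.1)$$
where $V_j$ is the Milnor lattice of $Y_0$ at $(0,0,j)$.

The group $H_2(Y_0)$ is also a quotient of the homology of the smoothing obtained by adding a small constant to the equation. This smoothing deforms $\sigma$-equivariantly to $\xi_1^2+\xi_2^3+\xi_3^m=1$. There $\sigma$ acts through the monodromy of the cusp $\xi_1^2+\xi_2^3$, by the Thom-Sebastiani theorem. Hence $\sigma^2-\sigma+1=0$ on $H_2(Y_0)$. As $m$ is prime to $6$, the map $h-1=\sigma^m-1$ is bijective on this group. So $C(F)$ is the sum of the cokernels of $h-1$ on the $V_j$.

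Near $(0,0,j)$ the family is $\sigma$-equivariantly isomorphic to $\xi_1^2+\xi_2^3+\xi^{e_j}=z^{c_j-e_j}$. Let $\zeta$ be a primitive sixth root of unity. By (1.2) we have
$$V_j=\Z[\zeta][T]/(1+T+\dots+T^{e_j-1}),\qquad\sigma=\zeta,\qquad h_0=(\zeta T)^{c_j-e_j}.$$
Thus $h=\zeta^{k_j}T^{c_j}$. Since $T\mapsto T^{c_j}$ is an automorphism of this ring, we get
$$V_j/(h-1)V_j\cong\Z[\zeta]\big/\bigl(\textstyle\sum_{i=0}^{e_j-1}\zeta^{-ik_j}\bigr).$$
This is $(\Z/e_j)^2$ in the first group, $\Z^2$ in the second, and $0$ in the third. Lemma~5.2 follows.
\msn
{\bf 5.3. End of the proof of Theorem 3.} By Lemmas~3.2, 3.3 and 5.2 together with Proposition~2.3, it remains to find smooth families $F'$ of type $(2,3,5)$ and arbitrarily large depth with $C(F')\cong\Z^\varepsilon$.

The base of the miniversal deformation of $x_1^2+x_2^3+x_3^5$ is $\mathfrak h/W$, where $W$ is the Weyl group of $E_8$ and $\mathfrak h$ is its complex reflection representation. The smooth fibers lie over the regular orbits. The monodromy is that of the covering $\mathfrak h^{\rm reg}\to\mathfrak h^{\rm reg}/W$, acting on the root lattice $H$, see \cite{Br2}, \cite[Chapter 3]{AGV}.

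Let $w$ be the product of $8-\varepsilon$ distinct simple reflections, with roots $\alpha_i$. The coefficients of the $\alpha_i$ in $(w-1)\xi$ are obtained from the numbers $\xi\cdot\alpha_i$ by a triangular matrix with diagonal entries $\pm1$. Since $H$ is unimodular, $(w-1)H$ is the span of the $\alpha_i$. Hence $H/(w-1)H\cong\Z^\varepsilon$.

We realize $w$ by an arc as in \cite{KL}. Let $k$ be its order, and write a regular vector as $\sum_{j=0}^{k-1}u_j$ with $wu_j=e^{2\pi ij/k}u_j$. The vector
$$u(\tau):=\tau^{kR}\,\textstyle\sum_j\tau^ju_j$$
is regular for $\tau=1$, and hence for all small $\tau\ne0$. It satisfies $u(e^{2\pi i/k}\tau)=w\,u(\tau)$. Its image in $\mathfrak h/W$ is therefore a holomorphic function of $t=\tau^k$, divisible by $t^R$. This arc defines a smooth family of depth at least $R$ whose monodromy is conjugate to $w^{\pm1}$. Theorem~3 is proved.
\msn
{\bf Example 5.4.} If $r$ is even, the factor $x_3^5$ may be omitted from (5.1.1), taking $m=\sum_je_j>1$. The family is then smooth, and the proof of Lemma~5.2 calculates the homology of the link directly. For instance, the link of
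$$x_1^2+x_2^3+\bigl((x_3-z)^2-z^7\bigr)\bigl((x_3-2z)^4-z^9\bigr)\bigl(x_3-3z-z^2\bigr)$$
has $H_2=(\Z/2\oplus\Z/4)^2$. By the result of \cite{Ko1} recalled in the introduction, it is not the link of any weighted homogeneous isolated singularity.

\end{document}
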